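# Moduli of curves moving on rational surfaces, and a problem of Segre

Claude

*Autonomous unpublished manuscript*

**Abstract.** Castorena and Ciliberto showed that curves of genus $g\ge 22$ in one linear system on one surface have at most $2g+1$ moduli. We find the exact maximum in every genus. We then let the surface vary. All curves of genus $g$ that move on some rational surface have at most $2g+9$ moduli, and at most $2g+7$ if $g\ge 20$. Finally, we prove that the general curve of genus $g$ moves in a linear system on a rational surface if and only if $g\le 10$. This answers a question going back to B. Segre, with no hypothesis on the linear system.

## 1. Introduction

We work over $\mathbb C$, and $g\ge2$. The *number of moduli* of an irreducible family of curves is the dimension of its image in $\mathcal M_g$. Linear systems with irreducible singular general member are covered by the statements below, after resolving their base points.

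### Previous results

**One surface.** Castorena and Ciliberto [CC] proved that, for $g\ge22$, a linear system of curves of genus $g$ has at most $2g+1$ moduli, with equality only for trigonal curves. Castryck and Voight [CV] treated nondegenerate curves on toric surfaces. There the maximum is $\min(2g+1,3g-3)$, except that it is $16$ for $g=7$. Classically, for $g\le 6$ a single linear system of plane curves dominates $\mathcal M_g$ [V, §2.1].

**Varying surfaces.** Let $R_g\subset\mathcal M_g$ be the set of curves $C$ that embed in some smooth rational surface with $\dim|C|\ge1$. Segre's problem ([S2]; see [V, §2.2] and the introduction of [Se]) asks when the general curve lies in $R_g$. The following was known.

- If the linear system is assumed regular (that is, $h^1=0$), then $g\le10$ [S2, V].
- If the curves have a nodal plane model, up to Cremona transformations, then $g\le12$ [V, §2.2].
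- Without hypotheses $g\le21$, because $\mathcal M_g$ is of general type for $g\ge22$ [HM, EH, FJP].

Sernesi [Se] treats the analogous question for non-rational surfaces.

### New results

Put
$$m(g)=3g-3\ \ (g\le6),\qquad m(7)=16,\qquad m(9)=20,\qquad m(g)=2g+1\ \ (g=8,\ g\ge10).$$

**Theorem A.** Consider an irreducible algebraic family of smooth curves of genus $g$, with $\mu$ moduli, on a fixed smooth projective surface $X$.

1. We have $\mu\le m(g)$. For every $g$, some linear system on a rational surface attains this bound.
2. If $X$ is rational and the general member has gonality at least $4$, then $\mu\le \frac{5g}3+5$. This is attained for every $g\ge6$ divisible by $3$.
3. If $g\ge13$ and $\mu=2g+1$, then a birational morphism $X\to\mathbb F_0$ or $X\to\mathbb F_1$ maps the general member to a smooth trisection. This is false for $g=12$.

Let $N_g\supset R_g$ be the set of curves $C$ that embed in some smooth rational surface with $C^2\ge0$. The dimension of $R_g$ or $N_g$ means the largest dimension of a locally closed subvariety contained in it.

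**Theorem B.** For every $g$ we have $\dim N_g\le 2g+9$. For $g\ge20$,
$$\dim N_g=2g+7\qquad\text{and}\qquad 2g+5\le\dim R_g\le 2g+7 .$$

So, for $g\ge 20$, all linear systems on all rational surfaces together give at most six more moduli than the best single system. I know of no earlier bound of the form $2g+O(1)$ for $R_g$. I do not determine which of the three values $\dim R_g$ takes.

**Theorem C.** The general curve of genus $g$ lies in $R_g$ for $g\le10$. For $g\ge11$ we have $\dim R_g<3g-3$.

The proofs combine Castelnuovo's method of adjunction, as in [CC], with a dimension count. The cases $g=11,12$ of Theorem C also use the deformation theory of pencils, following Sernesi [Se], together with a new estimate for non-reduced members.

## 2. Preliminaries

We use four standard facts.

**(F1)** Curves of gonality at most $k$ have at most $2g+2k-5$ moduli, with equality if $2\le k\le (g+2)/2$. Curves with a map of degree at least $2$ onto a curve of positive genus have at most $2g-2$ moduli.

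**(F2)** (Arbarello–Cornalba [AC]; see also [HMo, §3.B].) A family of distinct integral curves of geometric genus $g$ on a fixed smooth surface $Y$ has dimension at most $h^0(C,K_C-K_Y|_C)$. Here $C$ is the normalization of a general member.

**(F3)** On a rational surface $Y$ we have $H^2(T_Y)=0$ and $\chi(T_Y)=2K_Y^2-10$. A curve of geometric genus at least $2$ has finite stabilizer in $\operatorname{Aut}^0(Y)$. Indeed, otherwise it would be fixed pointwise by a subgroup $\mathbb G_a$ or $\mathbb G_m$, and such fixed curves are rational.

**(F4)** If $A$ is a nef and big divisor on a rational surface, then $-K\cdot A\le A^2+2$. This is the inequality $\chi(K+A)=h^0(K+A)\ge0$.

### A dimension count

Let $C\to Y$ be a map from a smooth curve to a smooth rational surface, birational onto its image $C_Y$. Put
$$u(Y)=-K_Y\cdot C_Y,\qquad s(Y)=-K_Y^2,\qquad \kappa(Y)=u(Y)+2s(Y).$$
Blowing up a double point of $C_Y$ does not change $\kappa$.

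**Lemma 1.** Take an irreducible family of such maps, with $Y$ allowed to vary, in which $C$ has $z$ moduli. For a general member,
$$z\le g+9+\kappa(Y)+h^0(K_Y|_C).\tag{1}$$
More generally, suppose each member comes with a composition $Y'\to Y$ of $p$ blow-ups, $\beta$ of whose centres are infinitely near points. Then
$$z\le g+9+\kappa(Y')+h^0(K_{Y'}|_C)-\beta.\tag{2}$$

*Proof.* Shrink and cut the base so that $h^0(K_{Y'}|_C)$ is constant, the base has dimension $z$, and its map to $\mathcal M_g$ has finite fibres.

Locally the base maps to the Kuranishi space of $Y$, which has dimension $h^1(T_Y)$. Over the fibre of this map the family of surfaces is trivial. Translate the curves of this subfamily by $\operatorname{Aut}^0(Y)$. By (F3) we obtain a family of curves on a fixed $Y$, of dimension at least $z+2K_Y^2-10$.

The centres of $Y'\to Y$ depend on at most $2p-\beta$ parameters. Fixing them leaves a family on a fixed $Y'$, of dimension at least $z-2s(Y')-10+\beta$. By (F2) and Riemann–Roch, this is at most $g-1+u(Y')+h^0(K_{Y'}|_C)$. This proves (2), and (1) is the case $p=0$. ∎

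For plane curves of degree $n$, (1) is the classical bound $z\le g+3n-9$.

### Adjunction

Let $C=C_0$ be a smooth curve on a rational surface $X=Y_0$, with $C^2\ge0$. We construct pairs $(Y_i,C_i)$, with $C_i$ nef, as follows.

Let $t_i$ be the largest $t$ for which $C_i+tK_{Y_i}$ is nef. By the cone theorem, $C_i+t_iK_{Y_i}$ vanishes on some $K$-negative extremal ray. (The relevant minimum is attained, since $C_i$ meets $(-1)$-curves in non-negative integers.)

- If the ray is spanned by a $(-1)$-curve $E$, contract $E$, let $C_{i+1}$ be the image of $C_i$, and put $m_{i+1}=C_i\cdot E=t_i$.
- Otherwise stop, and put $\tau=t_i$.

In the first case $C_i+t_iK_{Y_i}$ is a pull-back from $Y_{i+1}$. Hence $m_1\le m_2\le\dots\le\tau$.

We call the $Y_i$ *models*. The last model is either $\mathbb P^2$, with a curve of degree $3\tau$, or some $\mathbb F_a$, with a curve of degree $2\tau$ on the fibres $G$. On $\mathbb F_a$ the curve has class $-\tau K+\alpha G$ with $\alpha\geq0$. So $u>0$ on the last model in both cases. Also
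$$u(Y_0)=C_0^2-2g+2,\quad u(Y_i)=u(Y_{i-1})+m_i,\quad s(Y_i)=s(Y_{i-1})-1,\quad C_i^2=C_{i-1}^2+m_i^2.\tag{3}$$
Since all $m_i\le\tau$, the class $C_Y+\tau K_Y$ is pseudoeffective on every model $Y$.

Two models will be used repeatedly.

- $S$ is obtained by making all the contractions with $m_i\le1$. The curve is still smooth on $S$, and we still call it $C$. If $\tau\ge2$, then $C+2K_S$ is nef.
- $W$ is obtained by making all the contractions with $m_i\le2$. If $\tau\ge3$, then $C_W+3K_W$ is nef.

Write $d=C^2$ on $S$, and let $\delta$ be the number of blow-ups in $S\to W$. Then
$$\kappa(S)=\kappa(W),\qquad C_W^2=d+4\delta,\qquad u(W)=d-2g+2+2\delta.\tag{4}$$

All these data are parametrized by countably many varieties. So an irreducible subvariety of $N_g$ (or $R_g$) is dominated by one irreducible family of pairs $(X,C)$ with $C^2\ge0$ (or $\dim|C|\ge1$), in which the contractions are made simultaneously. We always work with a general member of such a family.

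## 3. Proof of Theorem A

We may assume $\mu>0$, so $C$ is nef.

If $X$ has non-negative Kodaira dimension, then $C^2\le2g-2$, so $\mu\le h^0(\mathcal O_C(C))\le g$. If $X$ is irrational ruled, then $C$ covers the base of the ruling, and $\mu\le2g-2$ by (F1). In both cases $\mu<m(g)$. From now on $X$ is rational.

**The case $\tau<2$.** Here $S$ is the last model. Either $C$ has gonality at most $3$, so that $\mu\le2g+1$, or $C$ is a smooth plane quintic, so that $g=6$ and $\mu\le12$.

**The case $\tau\ge2$.** We may assume $\mu>g$. On $S$, put $r=\dim|C|=h^0(\mathcal O_C(C))$, $u=u(S)$ and $A=C+2K$.

Since $r>g$, the bundle $\mathcal O_C(C)$ is non-special, so $r=g-1+u$. The divisor $A$ is nef, and $A^2=2g-2-3u+4K^2$. By (F3), $\mu\le r-\max(0,2K^2-10)$. Therefore
$$3\mu\le 5g-5-A^2+\min(4K^2,\;30-2K^2)\le5g+15.\tag{5}$$

This proves the inequality in (2). Together with $\mu\le3g-3$, it also proves $\mu\le m(g)$, unless $g=8$ and $\mu=18$.

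In that case (5) forces $K^2=5$ and $A^2\le1$. From $3u=34-A^2$ we get $A^2=1$ and $u=11$, so $K\cdot A=-1$. This contradicts the Hodge index inequality $K^2A^2\le(K\cdot A)^2$.

**Equality for $g\ge13$.** Here $5g/3+5<2g+1$. So $\mu=2g+1$ forces $S=\mathbb F_a$ with $C$ a trisection. Then $r=2g+7$. Since $\dim\operatorname{Aut}\mathbb F_a=a+5$ for $a\ge1$, we get $a\le1$.

**Examples.** For $g\le6$ see [V, §2.1]. For $g\ge5$, the general trigonal curve is a trisection of $\mathbb F_0$ or $\mathbb F_1$ (Maroni; see [CC, §2]). This gives $2g+1$ moduli.

For the remaining examples we use Bott vanishing: $H^1(\Omega^1_S\otimes M)=0$ for every ample $M$. It holds on smooth toric surfaces and on the quintic del Pezzo surface [T].

On such a surface, suppose $K+C$ is ample. Serre duality gives $H^1(T_S(-C))=0$, so $H^0(T_S|_C)=H^0(T_S)$. This space is the kernel of the Kodaira–Spencer map $H^0(\mathcal O_C(C))\to H^1(T_C)$. Hence $|C|$ has exactly $r-h^0(T_S)$ moduli.

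- On the del Pezzo surface of degree $6$, the system $|-2K|$ has $g=7$ and $18-2=16$ moduli.
- On the del Pezzo surface of degree $5$, let $G$ be a conic and $n\ge0$. The system $|-2K+nG|$ has $g=6+3n$ and $15+5n=5g/3+5$ moduli.

In the second example the general curve has gonality $4$. For $g=6$ it is general in moduli. For $g\ge9$, the very ampleness of $K+C$ excludes a $g^1_2$, and the Castelnuovo–Severi inequality applied to the $g^1_4$ cut by $|G|$ excludes a $g^1_3$.

Taking $n=1$ gives $20$ moduli in genus $9$. Taking $n=2$ gives a non-trigonal system with $25$ moduli in genus $12$. ∎

## 4. Proof of Theorem B

**Proposition 2.** Take an irreducible family of pairs $(X,C)$, with $X$ rational and $C^2\ge0$, having $z\ge2g+8$ moduli. Assume $(g,z)\ne(12,32)$. Then $\tau>3$, and $D=C_W+3K_W$ is nef and big. With $\kappa=\kappa(W)$,
$$z\le g+9+\kappa,\qquad 4(\kappa-g+1)+d+D^2=K_W^2.\tag{6}$$

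*Proof.* Since $z\le3g-3$, we have $g\ge11$. By (F1), $C$ has gonality at least $7$.

If the last model is ruled, then $2\tau\ge7$. If it is $\mathbb P^2$, the degree $n=3\tau$ satisfies $g+3n-9\ge2g+8$, so $n\ge10$. Thus $\tau>3$.

On a model $Y$ with $u(Y)\ge-6$ we have $C_Y^2\ge2g-2+u(Y)>0$. Since $C_Y+\tau K_Y$ is pseudoeffective, $C_Y+3K_Y$ is then big.

A line bundle of degree $a$ on $C$ has $h^0\le1$ if $a\le6$, and hence $h^0\le a-5$ if $a\ge6$. So (1) gives
$$\kappa(Y)\ge g-2\ \text{ if }u(Y)\ge-6,\qquad\quad 2s(Y)\ge g+4\ \text{ if }u(Y)\le-6.\tag{7}$$

*Step 1: $u(W)\ge-6$.* Suppose not. Let $Y=Y_i$ be the first model with $u\ge-6$, and write $u,s$ for its invariants. Then $j=m_i\ge3$.

Applying (7) to $Y_i$ and to $Y_{i-1}$ gives $u+2s\ge g-2$ and $2s\ge g+2$. The divisor $A=C_Y+jK_Y$ is nef, and
$$a:=-K_Y\cdot A=u+js\ \ge\ g-2+\tfrac12(j-2)(g+2).\tag{8}$$
By (3),
$$C_Y^2=C_0^2+\sum_{l\le i}m_l^2\le j\Big(C_0^2+\sum_{l\le i}m_l\Big)=j(2g-2+u).$$
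Therefore
$$0\le A^2=C_Y^2-2ju-j^2s\le j(2g-2-a).\tag{9}$$

If $j\ge4$, then (8) gives $a\ge2g$, contradicting (9). So $j=3$ and $A$ is big. By (F4) and (9), $a-2\le3(2g-2-a)$, that is, $a\le 3g/2-1$. This is the reverse of (8), so equality holds throughout:
$$z=2g+8,\quad 2s=g+2,\quad u=-4,\quad C_0^2=0,\quad m_l\in\{0,3\}\ \ (l\le i).$$

Thus $g$ is even, and $3$ divides $\sum_{l\le i} m_l=2g-6$. As $(g,z)\neq(12,32)$, we get $g\ge18$.

The model $Y_{i-2}$ has $u=-10$ and $\kappa=g-4$. By (1), $C$ carries a line bundle of degree $10$ with at least three sections, and so maps to $\mathbb P^2$.

- If this map is birational onto its image, then $z\le g+21<2g+8$.
- Otherwise $C$ has gonality at most $5$ or is a multiple cover of an irrational curve, which contradicts (F1).

This proves Step 1.

*Step 2.* By Step 1, $D$ is nef and big, and $\kappa\ge g-2$. From (4), $C_W^2=2u(W)+4g-4-d$. Substituting this in $D^2=C_W^2-6u(W)+9K_W^2$ gives the identity in (6).

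The identity shows $K_W^2\ge-3$. So $u(W)=\kappa+2K_W^2\ge g-8>0$, and hence $h^0(K_W|_C)=0$. Now (1) gives $z\le g+9+\kappa$. ∎

**Upper bounds in Theorem B.** Note that $\kappa=-K_W\cdot D+K_W^2$.

Suppose $z\ge2g+10$. Then $g\ge13$ and $\kappa\ge g+1\geq14$. By (6), $K_W^2=9$ and $D^2=1$. So $W=\mathbb P^2$ and $D$ is a line, which gives $\kappa=12$, a contradiction. Hence $\dim N_g\le 2g+9$.

Suppose $z\ge2g+8$ and $g\ge20$. Then $\kappa\ge g-1\ge19$, and (6) gives $D^2\le K_W^2$.

- If $K_W^2\le8$, then (F4) gives $\kappa\le2K_W^2+2\le18$.
- If $W=\mathbb P^2$, then $\deg D\le3$, so again $\kappa\le18$.

Both are contradictions. Hence $\dim N_g\le2g+7$ for $g\ge20$.

**Lower bounds.** Resolving a curve of arithmetic genus $p_a$ and geometric genus $g$ lowers its self-intersection by at most $4(p_a-g)$, because $m^2\le4\binom m2$ for $m\ge2$. Also, a smooth curve with $C^2\ge g$ on a rational surface moves, by Riemann–Roch.

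Let $3\le k\le(g+2)/2$. By a theorem of Segre ([S1]; see [AC]), the general $k$-gonal curve has a plane model of degree $n=\lceil(g+k+2)/2\rceil$ with a point of multiplicity $n-k$. Blow up that point, then resolve the remaining singularities. This gives
$$C^2\ge k(2n-k)-2(k-1)(2n-k-2)+4g .$$

- For $k=5$ the right side is $4g+31-6n\ge g+7$. So $\dim R_g\ge2g+5$ for $g\ge8$.
- For $k=6$ it is $4g+44-8n\ge8$. So $\dim N_g\ge2g+7$ for $g\ge10$. ∎

## 5. Proof of Theorem C

For $g\le6$ use Theorem A. For $7\le g\le9$, the general curve has a plane model of degree $8$, whose resolution has $C^2\ge4g-20\ge g$. For $g=10$ the general curve is $6$-gonal, and the construction above gives $C^2\ge12$. So the general curve lies in $R_g$ for $g\le10$.

For $g\ge13$, Theorem B gives $\dim R_g\le2g+9<3g-3$.

It remains to exclude $g=11,12$. Suppose that a family of pairs $(X,C)$ with $\dim|C|\ge1$, over an irreducible base $T$, dominates $\mathcal M_g$. Proposition 2 applies. We replace $X$ by $S$.

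### 5.1. Numerical possibilities

Put $\rho=\kappa-(2g-12)$. By (6),
$$\rho\ge0,\qquad 4(\rho+g-11)+d+D^2=K_W^2\le9.\tag{10}$$
By (4), $d\equiv\rho\pmod 2$. As before, $K_W^2-D^2=8$ forces $W=\mathbb P^2$, $D$ a line and $\kappa=12$. So one of the following holds:

- $\rho=0$ and $d\le6$;
- $\rho=1$, $g=11$ and $d\in\{1,3\}$;
- $\rho=2$, $g=11$, $d=0$, and $C_W$ is a plane curve of degree $10$.

From (10) we also get
$$u(W)=\kappa+2K_W^2\ge12+8\rho+2d.\tag{11}$$

Put $L=\mathcal O_S(C)$. Since $d\le 6$ is less than the gonality, $h^0(L|_C)\le1$. So $B=|C|$ is a pencil, and Riemann–Roch gives $h^1(L)=g-d$. Enlarging $T$, we may assume that $C$ is a general member of $B$.

### 5.2. Deformations of the surface that fix the curve

**Lemma 3.** $h^1(T_S(-C))=\rho$.

*Proof.* We first show that at most $\rho$ of the $\delta$ centres of $S\to W$ are infinitely near points. Otherwise we can choose a set of at most $2\rho+2$ centres that contains the predecessors of each of its elements and has exactly $\rho+1$ infinitely near points. Let $Y'\to W$ be the blow-up of this set. Then $\kappa(Y')=\kappa$, and $u(Y')>0$ by (11). So (2) gives $3g-3\le3g-4$, which is absurd.

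Thus $S$ contains at least $\delta-2\rho$ disjoint $(-1)$-curves $E$ with $C\cdot E=2$. If the general member $C$ is tangent to such an $E$, then $C\cap E$ lies in the base scheme of the pencil, which has length $d$. So all but at most $d/2$ of these curves are transverse to $C$.

Next we show $H^2(T_S(-\log C))=0$. Let $\alpha$ lie in the dual space $H^0(\Omega_S^1(\log C)(K_S))$. Its pull-back to $E$ is a section of $\Omega_E^1(K_S+C)$. This bundle has degree $-1$, so the pull-back vanishes.

At a transverse intersection point choose coordinates with $E=\{x=0\}$ and $C=\{y=0\}$, and write $\alpha=a\,dy/y+b\,dx$. Then $a|_E=0$, so the residue $a|_C$ vanishes at that point.

The residue is a section of $K_S|_C$, which has degree $2g-2-d$. By (4) and (11), the number of zeros we have found is at least
$$2\delta-4\rho-d=(2g-2-d)+(u(W)-4\rho-d)>2g-2-d .$$
So the residue is zero, and $\alpha\in H^0(\Omega^1_S(K_S))=H^2(T_S)^*=0$.

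Now consider
$$0\to T_S(-C)\to T_S(-\log C)\to T_C\to0 .$$
The map $H^1(T_S(-\log C))\to H^1(T_C)$ is onto, because $T$ dominates $\mathcal M_g$. Hence $H^2(T_S(-C))=0$. Also $H^0(T_S(-C))=0$ by (F3). Therefore
$$h^1(T_S(-C))=\chi(T_S|_C)-\chi(T_S)=\big(u(S)+2-2g\big)+\big(10+2s(S)\big)=\rho.\qquad∎$$

### 5.3. Non-reduced members of the pencil

Let $C_b=\sum n_i\Gamma_i$ be a non-reduced member of $B$, with distinct irreducible components $\Gamma_i$. Put
$$Q_b=\sum(n_i-1)\Gamma_i,\qquad \ell_b=\sum_{i<j}\Gamma_i\cdot\Gamma_j .$$
Summing over the non-reduced members, put $\ell=\sum\ell_b$ and $q=\sum h^1(L|_{Q_b})$.

**Proposition 4.** $\ell\le\rho$ and $q\ge g-d-\rho$.

The idea of using the positivity of the sheaf $\mathcal E$ below is due to Sernesi [Se]. We do not quote his inequality, because we must allow the sheaf $R^1f_*\mathcal J$ below to be non-zero.

*Proof.* Let $\Sigma\subset S\times B$ be the universal curve, with projection $f:\Sigma\to B$. Let $\mathcal T$ be the pull-back of $T_S$ to $\Sigma$, and let $\mathcal N=(L\boxtimes\mathcal O(1))|_\Sigma$.

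Differentiating the equation of $\Sigma$ along $S$ gives a complex $[\mathcal T\to\mathcal N]$ in degrees $0,1$. Let $\mathcal J$ be its cokernel, and put
$$\mathcal E=R^1f_*[\mathcal T\to\mathcal N]=\mathcal Ext^1_f(\Omega^1_{\Sigma/B},\mathcal O_\Sigma).$$
A first-order deformation of $\Sigma$ over $B$ gives a section of $\mathcal E$. Its value at a smooth member is the Kodaira–Spencer class of that member. Its image in $f_*\mathcal J$ is given locally by the variation of the equation of $\Sigma$.

The fibres of $f$ are one-dimensional. So $\mathcal E\to f_*\mathcal J$ is onto, and $\overline{\mathcal E}=\operatorname{coker}(f_*\mathcal N\to\mathcal E)$ sits in an exact sequence
$$0\to\overline{\mathcal E}\to R^1f_*\mathcal T\to R^1f_*\mathcal N\to R^1f_*\mathcal J\to0.\tag{12}$$
We bound $\chi(\overline{\mathcal E}(-1))$ from above and from below.

*Step 1: the middle terms of (12).* From $0\to\mathcal O\to L\boxtimes\mathcal O(1)\to\mathcal N\to0$ we get
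$$f_*\mathcal N=\big(H^0(L)\otimes\mathcal O(1)\big)/\mathcal O,\qquad R^1f_*\mathcal N=\mathcal O(1)^{g-d}.$$
Next use
$$0\to T_S(-C)\boxtimes\mathcal O(-2)\to T_S\boxtimes\mathcal O(-1)\to\mathcal T(-1)\to0 .$$
The Künneth formula and Lemma 3 give $h^1(\mathcal T(-1))=\rho$. By the Leray spectral sequence, $h^0\big((R^1f_*\mathcal T)(-1)\big)\le\rho$.

*Step 2: the sheaf $\mathcal J$.* Reduced members contribute only finite-length pieces to $\mathcal J$. Let $C_b$ be non-reduced, and let $\mathcal J_b$ be the part of $\mathcal J$ lying over $b$. Let $\sigma_0,\sigma_1\in H^0(L)$ define $C_b$ and $C$.

The support of $\mathcal J$ is defined locally by $\sigma_0+t\sigma_1$ and its two partial derivatives along $S$. Since $C$ is smooth, at each point one of these three equations can be solved for $t$. So the support embeds in $S$, with ideal generated by the $2\times2$ minors of
$$\begin{pmatrix}\sigma_0&\partial_x\sigma_0&\partial_y\sigma_0\\ \sigma_1&\partial_x\sigma_1&\partial_y\sigma_1\end{pmatrix}.$$
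Thus $\mathcal J_b=L/I_bL$, where $I_b$ is the part of this ideal supported on $\operatorname{Sing}C_b$.

Put $\mathfrak a_b=\sum_i\mathcal O_S(\Gamma_i-C_b)\subset\mathcal O_S$. If $\gamma_i$ is a local equation of $\Gamma_i$, this ideal is generated by the $\sigma_0/\gamma_i$. It contains $\sigma_0$ and its partial derivatives. Hence
$$I_b\subset\mathfrak a_b\subset\mathcal O_S(-Q_b).$$
These three ideals agree outside a finite set. So $\mathcal J_b\to L|_{Q_b}$ is onto with kernel of finite length. It follows that $R^1f_*\mathcal J$ has length $q$. Now (12) and Step 1 give
$$\chi(\overline{\mathcal E}(-1))\le\rho,\qquad \chi(\overline{\mathcal E}(-1))\le\rho-(g-d)+q.\tag{13}$$

*Step 3: a finite-length quotient of $\overline{\mathcal E}$.* Put $\Phi=\sum\Gamma_i$. Up to a twist, $\mathcal O_S(-Q_b)/\mathfrak a_b$ is the cokernel of the injection
$$\bigoplus_i\mathcal O_{\Gamma_i}(\Gamma_i-\Phi)\to\mathcal O_\Phi .$$
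Its length is therefore $\chi(\mathcal O_\Phi)-\sum\chi(\mathcal O_{\Gamma_i})+2\ell_b=\ell_b$.

By Step 2, the image of $H^0(\mathcal J_b)\to H^0(L/\mathfrak a_bL)$ contains the $\ell_b$-dimensional space $H^0(L(-Q_b)/\mathfrak a_bL)$. This space meets $\mathbb C\sigma_1$ only in $0$, because $\sigma_1$ does not vanish identically on $Q_b$.

The sheaf $f_*\mathcal N$ maps into $\mathbb C\sigma_1$. So restriction to the non-reduced fibres defines a map to a skyscraper sheaf,
$$\lambda:\overline{\mathcal E}\longrightarrow\bigoplus_b H^0(L/\mathfrak a_bL)/\mathbb C\sigma_1 .$$
Since $\mathcal E\to f_*\mathcal J$ is onto, the image of $\lambda$ has length at least $\ell$.

*Step 4: the kernel of $\lambda$.* After a generically finite base change and shrinking $T$, we may assume the following. The bundle of pencils over $T$ is trivial. The non-reduced members are given by sections of it. Their components form flat families over $T$, with constant multiplicities.

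A tangent vector at our general point of $T$ gives a section of $\overline{\mathcal E}$. Along this vector the member $C_b$ keeps the form $\sum n_i\Gamma_i$. So there is a constant $c$, recording the motion of $b$ in $B$, such that locally and up to a unit
$$\sigma_0+\varepsilon(\dot\sigma_0+c\sigma_1)=\prod_i(\gamma_i+\varepsilon\dot\gamma_i)^{n_i}\qquad(\varepsilon^2=0).$$
Hence $\dot\sigma_0+c\sigma_1\in\mathfrak a_b$, and the section lies in $\mathcal E'=\ker\lambda$.

Since $T$ dominates $\mathcal M_g$, these sections generate $\mathcal E'$ at the point $[C]\in B\cong\mathbb P^1$. So $\mathcal E'$ is a direct sum of a torsion sheaf and line bundles of non-negative degree. Thus $\chi(\mathcal E'(-1))\ge0$.

By Step 3, $\chi(\overline{\mathcal E}(-1))\ge\ell\ge0$. Together with (13), this proves both inequalities. ∎

### 5.4. The contradiction

By §5.1, $g-d-\rho>0$. So $q>0$, and the pencil has a non-reduced member. All its members are connected.

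If a member has the form $m\Phi$ with $m\ge2$, then $m=2$, because $C\cdot E=2$ for some curve $E$. In that case $d=4\Phi^2$.

**Case 1: every non-reduced member is $2\Phi$ with $\Phi$ reduced.** There is only one such member. Indeed, $\operatorname{Pic}S$ is torsion-free, so two of them would have equations $\varphi^2$ and $\varphi'^2$, with $\varphi,\varphi'$ sections of the same line bundle. Every member would then be reducible or non-reduced.

Here $d\in\{0,4\}$, so §5.1 and Proposition 4 give $q\ge7$. On the other hand, the equation of $C$ gives an injection $\mathcal O_\Phi\to L|_\Phi$ with finite cokernel. Hence
$$q\le p_a(\Phi)=\frac{g+1}2-\frac d8<7,$$
a contradiction.

**Case 2: some member $C_b$ has components of different multiplicities.** Choose a component $\Gamma$ of maximal multiplicity $n$ that meets a component of smaller multiplicity. Proposition 4 gives $1\le\ell_b\le\rho$.

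*Suppose $\rho=2$.* Then $d=0$, so $C\cdot\Gamma=0$ and
$$-n\Gamma^2=\sum_{\Gamma_j\ne\Gamma}n_j\,\Gamma\cdot\Gamma_j .$$
As $\ell_b\le2$, the right side lies strictly between $0$ and $2n$. So $\Gamma^2=-1$.

But $C+2K_S\sim4H$, where $H$ is the pull-back of a line. So $K_S\cdot\Gamma=2H\cdot\Gamma$ is even. This contradicts the adjunction formula.

*Suppose $\rho=1$.* Then $g=11$ and $d\in\{1,3\}$, so $q\ge7$. Any other non-reduced member would have irreducible support, since $\ell\le 1$. That is impossible because $d$ is odd.

So $C_b$ is the only non-reduced member, and $C_b=n\Gamma+n'\Gamma'$ with $\Gamma\cdot\Gamma'=1$ and $n>n'$. From $0\le C\cdot\Gamma=n\Gamma^2+n'$ we get $\Gamma^2\ge0$. Then $n\,C\cdot\Gamma\le d\le3$ gives
$$\Gamma^2=0,\qquad n'=C\cdot\Gamma=1,\qquad n\in\{2,3\}.$$

Since $K_S+C$ is nef,
$$n\,(2p_a(\Gamma)-1)=n\,(K_S+C)\cdot\Gamma\le(K_S+C)\cdot C=20 .$$
So $p_a(\Gamma)\le5$ if $n=2$, and $p_a(\Gamma)\le3$ if $n=3$.

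The sheaf $L|_{(n-1)\Gamma}$ is filtered by $n-1$ line bundles of degree $1$ on $\Gamma$. Each has $h^0\le2$, and hence $h^1\le p_a(\Gamma)$. Therefore $q\le(n-1)p_a(\Gamma)\le6$, a contradiction.

This excludes $g=11$ and $g=12$, and proves Theorem C. ∎
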